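\documentclass[draftclsnofoot,onecolumn,12pt]{IEEEtran}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Example}{Example}
\newtheorem{Lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{The Optimal Coding Radius for Finitary Isomorphisms of Memoryless Sources}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Invertible, translation-equivariant coding between two memoryless sources of equal entropy on $\Z^d$ is considered. The cost of such a code is its \emph{coding radius}, the distance up to which the input must be read to produce one output symbol. It is known that the radius cannot have a finite moment of order $d/2$ when the two varentropies differ, whereas general constructions reach only the moments of order below $1/2$. A code based on quantized type classes is introduced. For every dimension and every pair of finite-alphabet sources of equal entropy, the radii of this code and of its inverse exceed $n$ with probability $\mathcal{O}(n^{-d/2})$. A converse shows that this order is exact whenever the varentropies differ. The upper bound carries no logarithmic factor, and it improves on earlier results already for $d=1$.
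\end{abstract}

\section{Introduction}
\IEEEPARstart{E}{ntropy} decides whether one memoryless source can be recoded into another without loss. Ornstein \cite{ornstein} proved that two i.i.d.\ processes of equal entropy are isomorphic. Keane and Smorodinsky \cite{ks} proved that, for finite alphabets, the isomorphism can be \emph{finitary}: each output symbol is computed from a finite, though random, portion of the input, and the same holds for the inverse. Neither theorem says how large this portion has to be.

The usual measure of its size is the tail of the coding radius $R$. If the output has strictly smaller entropy than the input, exponential tails are achievable \cite{hhpr}. At equal entropy the tails are much heavier. On $\Z$, an isomorphism with finite mean radius in both directions exists only if the two distributions are permutations of each other \cite{parry,schmidt}. Harvey and Peres \cite{hp} showed that $\E R^{1/2}<\infty$ already forces the varentropies to agree. Gabor \cite{gabor} extended this to $\Z^d$, with $d/2$ in place of $1/2$.

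The known constructions do not meet these bounds in general. Meshalkin's code \cite{meshalkin} has a tail of order $n^{-1/2}$, but it applies to special dyadic distributions, as do the codes of \cite{hp}. The problem of constructing isomorphisms between general sources with explicit tail bounds is posed in \cite{hhpr}. The best general result that we know of is due to Gabor and is reported in \cite[Sec.~1]{gabor}: on $\Z$, any two sources of equal entropy are isomorphic with finite moments of every order below $1/2$. Applying it to each line of $\Z^d$ gives the same range in every dimension. This leaves open the exact order of the tail for $d=1$, and all exponents between $1/2$ and $d/2$ for $d\geq2$.

Our construction resembles an idea of Iri and Kosut \cite{ik} from universal compression, and we adopt their terminology. They showed that grouping sequences by the exact value of a sufficient statistic, which gives \emph{point} types, is in general suboptimal. It is better to group them by a cell of values, which gives \emph{quantized} types, and then to count the classes. The codes of \cite{meshalkin,hp} are point type codes: they match words of exactly equal probability, and for generic sources there are no such words. We quantize the self-information instead. A block is read until its information passes a threshold, and the resulting classes, which are only approximately equiprobable, are treated as interchangeable. As with the $\epsilon$-coding rate of \cite{ik}, the threshold lies a constant number of standard deviations from the mean, and a fixed overflow probability is tolerated.

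Our framework is that of Keane and Smorodinsky \cite{ks}. From them we take markers and fillers, an intermediate source, the cutting of fillers at an information threshold, and a marriage lemma applied in alternating directions. We work with couplings, as in del Junco \cite{deljunco}, and our stopping rule is that of Tunstall \cite{tunstall}. Two further ingredients give the sharp order. First, overflows at successive scales are shown to be nearly independent, so a fixed overflow probability costs only a constant factor. Second, the intermediate source is arranged in layers. This is needed because a composition of two heavy-tailed codes can have a much heavier tail than either of them. The layers ensure that the second code, at each scale, reads only symbols that the first code delivers at about that scale.

We show that any two finite-alphabet memoryless sources of equal entropy on $\Z^d$ are isomorphic by a code that satisfies, in both directions,
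\begin{equation}
\Pb[R>n]=\mathcal{O}\big(n^{-d/2}\big).
\end{equation}
When the varentropies differ, no code has a tail of smaller order. The converse is a quantitative form of the arguments in \cite{hp,gabor}, and the main contribution is the construction.

Section \ref{sec:problem} states the problem, and Section \ref{sec:code} describes the code. Section \ref{sec:main} gives the main theorem. Section \ref{sec:aux} collects the supporting lemmas, including a bound on the number of type classes. The theorem is proved in Section \ref{sec:proof}, and Section \ref{sec:concl} concludes. Three of the lemmas are proved in the appendices.

\section{Problem Statement}
\label{sec:problem}
Let $p$ and $q$ be strictly positive distributions on finite alphabets $\mathcal{X}$ and $\mathcal{Y}$, with the same entropy $h$. Let $X=(X_v)_{v\in\Z^d}$ and $Y=(Y_v)_{v\in\Z^d}$ be i.i.d.\ fields with these marginals. The varentropy $\sigma^2(p)$ is the variance of $-\log p(X_0)$. Logarithms are natural. Distances are in the maximum norm, and $B(v,r)$ is the set of sites within distance $r$ of $v$.

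A \emph{homomorphism} is a measurable map $\phi$ that commutes with translations and for which $\phi(X)$ has the law of $Y$. It is an \emph{isomorphism} if it is invertible almost everywhere. Its coding radius is
\begin{equation*}
R_\phi(x):=\min\big\{n:\ \phi(x')_0\text{ is a.e.\ constant on }\{x':x'=x\text{ on }B(0,n)\}\big\}.
\end{equation*}
The map is \emph{finitary} if $R_\phi(X)<\infty$ almost surely. We measure its performance by $\Pb[R_\phi>n]$.

The case $h=0$ is trivial. We therefore assume that both alphabets contain letters $0$ and $1$, and we write $p_*<1$ for the largest letter probability of $p$ and $q$. The symbols $C$ and $c$ stand for positive constants that may change from line to line.

\section{Quantized Type Code}
\label{sec:code}
The code passes from $X$ to $Y$ through an intermediate i.i.d.\ field $Z$. It has parameters $\omega,\ell,L,n_0$, which are chosen in this order. Until the last step of Section \ref{sec:ach}, the constants $C$ and $c$ do not depend on $n_0$, and $n_0$ is a sufficiently large multiple of $4$.

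\subsection{The Intermediate Source}
Let $h_2$ be the binary entropy function. Choose $\omega\in(0,1/6)$ with $1-3\omega>p_*$ and $h_2(3\omega)+8\omega\log2<h$. The \emph{marker word} of $X$ and of $Y$ is $10^{\ell-1}$, with probabilities $\alpha_p$ and $\alpha_q$ respectively. Choose $\ell\geq2$ so large that both values $\alpha\in\{\alpha_p,\alpha_q\}$ satisfy
\begin{equation}
\label{eq:alpha}
\alpha\leq\frac{1}{16\ell},\qquad 1-2\alpha\geq\sqrt{p_*},\qquad \frac{\alpha}{(1-3\omega)^{\ell-1}}\leq\frac{\omega}{2}.
\end{equation}
Put $c_1=\min\{\alpha_p,\alpha_q\}/(8\cdot3^d)$. For an integer $L\geq100$, put
\begin{equation*}
\beta=100L,\qquad \kappa=\beta^{-d/2}\leq\tfrac1{10},\qquad \epsilon=(\kappa^8/2)^4.
\end{equation*}
Since $\epsilon$ decays only polynomially in $L$, we can fix $L$ so that
\begin{equation}
\label{eq:L}
(1-c_1)^{L/24}\leq\epsilon.
\end{equation}

The letters of $Z$ and their probabilities are as follows.
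\begin{enumerate}
\item A letter $\mathsf{o}$ has probability $1-3\omega$.
\item Letters $\mathsf{m}_p$ and $\mathsf{m}_q$ have probabilities $\alpha_p/(1-3\omega)^{\ell-1}$ and $\alpha_q/(1-3\omega)^{\ell-1}$.
\item The \emph{deep} letters $\mathsf{e}_g$, $g\geq1$, have probabilities $\omega(1-\kappa)\kappa^{g-1}$.
\item Finitely many further letters share the remaining mass, which is at least $\omega$.
\end{enumerate}
Let $\eta\leq2\log2$ be the entropy of the geometric law $(1-\kappa)\kappa^{g-1}$. With a single letter in the last group, $Z$ has entropy less than $h$ by the choice of $\omega$. Splitting that letter raises the entropy continuously and without bound. We split it so that the entropy of $Z$ is exactly $h$.

For $j\geq0$, the \emph{truncation} $Z^{(j)}$ is obtained by merging the letters $\mathsf{e}_g$ with $g>j$ into one letter.

From here on we describe the code between $X$ and $Z$. We write $\alpha=\alpha_p$ and take $\mathsf{m}_p\mathsf{o}^{\ell-1}$ as the marker word of $Z$. It also has probability $\alpha$. The code between $Y$ and $Z$ is the same, with $q$ in place of $p$.

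\subsection{Fillers and Blocks}
A \emph{marker} is an occurrence of the marker word along the first coordinate direction. Markers cannot overlap, because their first letter is not repeated. Let $M$ be the set of their first sites. On each line, the maximal intervals of sites outside markers are called \emph{fillers}. Given $M$, the contents of the fillers are independent, and each is an i.i.d.\ word conditioned to contain no marker. All probabilities of contents and of classes below are conditional on $M$.

Let $I$ be a finite set of fillers, covering $|I|$ sites. Write $\imath_X(I)$ and $\imath_j(I)$ for minus the log-probability of the contents of $X$ and of $Z^{(j)}$ on $I$. Define
\begin{equation*}
H(I):=\E[\imath_X(I)\mid M],\qquad D(I):=\eta\,\E[\text{number of deep letters of $Z$ in $I$}\mid M].
\end{equation*}

For levels $j\geq1$, put $n_j=n_0\beta^j$ and $w_j=n_j^{1/4}$. Then $\kappa^j=(n_0/n_j)^{d/2}$. Let $k_j$ be the least integer with $(2n_j+1)^d\alpha^{k_j}\leq1/4$. A site is a level-$j$ \emph{candidate} if it starts a run of at least $k_j$ adjacent markers and is not immediately preceded by a marker. It is a level-$j$ \emph{center} if no other level-$j$ candidate lies within distance $n_j$.

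Blocks are formed in stages $j=1,2,\dots$. The \emph{units} of stage $j$ are of two kinds:
\begin{enumerate}
\item the blocks of lower levels that have not yet been attached to a center;
\item the fillers of length at most $w_j$ that lie in no block.
\end{enumerate}
The \emph{anchor} of a unit is its center in the first case and its first site in the second. Each unit whose anchor is within distance $Ln_j$ of a level-$j$ center is attached to the nearest such center, with ties broken lexicographically. The fillers of the units attached to one center form a \emph{level-$j$ block}. Such a block $I$ is \emph{large} if $|I|\geq(n_j/4)^d$.

\subsection{Quantized Type Classes}
For each block $I$ we define a partition of the possible $X$-contents of $I$ and a partition of the possible $Z$-contents. Their members are the \emph{type classes}. On each side we start from the product of the partitions of the units of $I$, where a single filler has the trivial partition. If $I$ is not large, this product is the final partition.

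Let $I$ be a large block of level $j$, and put $\delta(I):=\kappa^jD(I)$. For even $j$ we call $X$ the \emph{leader} and $Z$ the \emph{follower}. For odd $j$ the roles are exchanged. The thresholds are
\begin{equation}
\label{eq:thresholds}
t=H(I)-2\delta(I)\ \text{ for the leader},\qquad t=H(I)-4\delta(I)\ \text{ for the follower}.
\end{equation}
Each side has an ordered list of queries.
\begin{enumerate}
\item An $X$-query reveals the content of one filler. The fillers are taken in lexicographic order.
\item A $Z$-query $(i,f)$, with $0\leq i\leq j$, reveals $Z^{(i)}$ on the filler $f$. These queries are ordered by $i$ first and then by $f$.
\end{enumerate}
A class is \emph{heavy} if its probability exceeds $e^{-t}$, and \emph{light} otherwise. We repeatedly split each heavy class by the first query whose answer is not constant on it, as long as there is such a query. In the final partition, every heavy class therefore fixes the answers to all queries.

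By induction, an $X$-class fixes the contents of some fillers and leaves the others unconstrained. We call the sites of the latter \emph{open}. The $Z$-class of a level-$j$ block is a function of $Z^{(j)}$.

We next define a coupling $\pi_I$ of the $X$-class and the $Z$-class of each block. Take the product of the couplings of its units, and extend it to the refined partitions by refining the two sides conditionally independently. The couplings that have the same marginals, and whose support lies inside the support of this one, form a nonempty polytope. Let $\pi_I$ be a vertex of it, chosen by a rule that commutes with translations. Two classes are \emph{partners} if their pair has positive probability under $\pi_I$. By construction, partners in $I$ restrict to partners in every sub-block of $I$.

The following finite block bound is the form of the marriage lemma of \cite{ks} that we need.
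\begin{Theorem}
\label{thm:finite}
Suppose that the follower has $N$ classes in a large block, and let $t$ be the leader's threshold. The probability that the leader's class is light and has more than one partner is at most $Ne^{-t}$.
\end{Theorem}
\begin{proof}
The bipartite graph of partners has no cycle. Otherwise, adding and subtracting a small mass alternately along the cycle would show that $\pi_I$ is not a vertex. Hence the graph has fewer edges than nodes. Every class of the leader has a partner, so fewer than $N$ of them have two or more. Each light class has probability at most $e^{-t}$.
\end{proof}

\section{Main Result}
\label{sec:main}
The next theorem gives a bound valid for all pairs of sources, and shows that its order is optimal when the varentropies differ.
\begin{Theorem}
\label{thm:main}
Let $d\geq1$, and let $p$ and $q$ be distributions on finite alphabets with equal entropy. There are a finitary isomorphism $\phi$ from $X$ to $Y$ and a constant $C$ such that
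\begin{equation}
\label{eq:upper}
\Pb[R_\phi(X)>n]+\Pb[R_{\phi^{-1}}(Y)>n]\leq Cn^{-d/2}\qquad\text{for all }n\geq1.
\end{equation}
If $\sigma^2(p)\neq\sigma^2(q)$, there is a constant $c>0$ such that every finitary homomorphism $\phi$ from $X$ to $Y$ satisfies
\begin{equation}
\label{eq:lower}
\Pb[R_\phi(X)>n]\geq cn^{-d/2}\qquad\text{for all }n\geq1.
\end{equation}
\end{Theorem}

\begin{Example}
For $d=1$, the tail of order $n^{-1/2}$ that Meshalkin's code attains for $(\frac12,\frac18,\frac18,\frac18,\frac18)$ and $(\frac14,\frac14,\frac14,\frac14)$ is achievable for every pair of equal entropy, including pairs with a binary source.
\end{Example}

\begin{Example}
When the varentropies differ, an isomorphism with finite $\theta$-moments in both directions exists if and only if $\theta<d/2$. In particular, a finite mean radius is achievable exactly when $d\geq3$. In those dimensions, obstructions like those of \cite{krieger,schmidt} can concern only higher moments, such as the mean volume $\E R^d$. The remark on Krieger's results in \cite[Sec.~1]{gabor} should be read in this sense.
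\end{Example}

\section{Auxiliary Results}
\label{sec:aux}
The first lemma shows that $X$ and $Z$ carry the same conditional entropy in every filler.
\begin{Lemma}[Information in a Filler]
\label{lem:filler}
The set $M$ has the same law for $X$ and for $Z$. There are constants $C,\lambda_0>0$ such that the following hold for every filler $f$ and every $j\geq0$.
\begin{enumerate}
\item[(a)] $\E[\imath_j(f)\mid M]=H(f)-\kappa^jD(f)$. Moreover, $\eta\omega|f|\leq D(f)\leq\eta|f|$ and $D(f)\leq H(f)$.
\item[(b)] If $\xi$ is $\imath_X(f)$ or $\imath_j(f)$, centered at its conditional mean, then $\E[e^{\lambda\xi}\mid M]\leq e^{C|f|\lambda^2}$ for real $|\lambda|\leq\lambda_0$.
\item[(c)] $\imath_X(f)\geq\frac{|f|}{2}\log\frac{1}{p_*}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
See Appendix \ref{app:filler}.
\end{proof}

It follows from (a) that every large level-$j$ block satisfies
\begin{equation}
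\label{eq:delta}
\delta(I)\geq\eta\omega4^{-d}n_0^{d/2}n_j^{d/2}\geq\sqrt{n_j}.
\end{equation}

The next lemma describes the shape of the blocks and the range on which they depend.
\begin{Lemma}[Geometry of the Blocks]
\label{lem:geom}
For every $j\geq1$ the following hold.
\begin{enumerate}
\item[(a)] Whether $v$ is a level-$j$ center is determined by $X$ on $B(v,2n_j)$. Each cube of side $n_j$ contains a level-$j$ center with probability at least $c_1$.
\item[(b)] A level-$j$ block consists of fillers of length at most $w_j$ and lies within distance $2Ln_j$ of its center. It has at most $(5Ln_j)^d$ sites, and at most $(5L)^d$ such blocks meet $B(0,n_j)$.
\item[(c)] Whether $v$ lies in a level-$j$ block, and if so that block with its center and sub-blocks, is determined by $X$ on $B(v,8Ln_j)$. It is also determined by $Z^{(0)}$ on that ball.
\item[(d)] There is an event $\mathcal{N}_j$ of probability at most $e^{-cw_j}$ with the following property. If $\mathcal{N}_j$ does not occur and $B(0,(L-2)n_j)$ contains a level-$j$ center, then every site of $B(0,n_j)$ lies in a marker or in a large level-$j$ block.
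\end{enumerate}
\end{Lemma}
\begin{proof}
See Appendix \ref{app:geom}.
\end{proof}

We now count the classes. The bound is restored at every level, so no loss accumulates.
\begin{Lemma}[Number of Type Classes]
\label{lem:count}
A level-$j$ block $I$ has at most $\exp(H(I)-\kappa^jD(I))$ classes on each side. If $I$ is large, the follower has at most $\exp(H(I)-3\delta(I))$ classes.
\end{Lemma}
\begin{proof}
We use induction on $j$. Each unit $U$ of $I$ has at most $\exp(H(U)-\kappa^{j-1}D(U))$ classes. For a block this is the induction hypothesis, and for a single filler it follows from $D\leq H$. Since $H$ and $D$ are additive, the initial partition of $I$ has at most
\begin{equation}
\label{eq:initial}
\exp\big(H(I)-\kappa^{j-1}D(I)\big)
\end{equation}
classes. This settles the case in which $I$ is not large.

Let $I$ be large, and let $t$ be either threshold in (\ref{eq:thresholds}). Since $\kappa\leq1/10$, the quantity (\ref{eq:initial}) is at most $e^t$. The classes that get split after a given number of earlier splits are disjoint and heavy, so there are at most $e^t$ of them. A chain of splits has length at most $(j+1)|I|$. Each split produces at most $C^{w_j}$ classes. For $Z$, this holds because a query $(i,f)$ with $i\geq1$ is used only when $Z^{(i-1)}$ is already fixed on $f$. The number of final classes is therefore at most
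\begin{equation*}
e^t\big(1+(j+1)|I|C^{w_j}\big)\leq e^{t+\delta(I)},
\end{equation*}
where we used Lemma \ref{lem:geom}(b), (\ref{eq:delta}), and the size of $n_0$. Both claims follow from (\ref{eq:thresholds}).
\end{proof}

Combining Theorem \ref{thm:finite}, Lemma \ref{lem:count} and (\ref{eq:delta}), every large level-$j$ block satisfies
\begin{equation}
\label{eq:split}
\Pb[\text{the leader's class is light and has several partners}\mid M]\leq e^{-\delta(I)}\leq e^{-\sqrt{n_j}}.
\end{equation}

A single coupling of the two fields respects the matchings of all levels.
\begin{Lemma}[Limit Coupling]
\label{lem:limit}
There is a translation-invariant coupling of $X$ and $Z$ under which, almost surely, the two fields have the same markers and their classes in every block are partners.
\end{Lemma}
\begin{proof}
Fix $j$, and draw $M$. For each block $I$ of level at most $j$ that is still unattached after stage $j$, independently draw a pair of classes from $\pi_I$. Then draw the contents of $X$ and of $Z$ on $I$ from their laws given these classes. Draw all other fillers independently, and write the marker words at the markers.

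Given $M$, each field has its correct conditional law. By Lemma \ref{lem:filler} we obtain a translation-invariant coupling, and it has the required property for all blocks of level at most $j$.

These couplings have fixed marginals, so they are tight and have a weak subsequential limit as $j\to\infty$. By Lemma \ref{lem:geom}(c), a violation at a given site and level depends on finitely many coordinates. It therefore has probability zero in the limit.
\end{proof}

From now on $X$ and $Z$ are coupled in this way. Put $\gamma=10\eta/\log(1/p_*)$. A large level-$j$ block $I$ is \emph{successful} if the leader's class has exactly one partner and, in addition,
\begin{enumerate}
\item for even $j$, this partner determines $Z^{(j-1)}$ on $I$;
\item for odd $j$, this partner has at most $\gamma\kappa^j|I|$ open sites.
\end{enumerate}
In the second case the open sites are called \emph{level-$j$ holes}. Success depends only on the block and on the leader's class. When it occurs, the unique partner is almost surely the true class of the follower.

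\begin{Lemma}[Causes of Failure]
\label{lem:success}
Let $I$ be a large level-$j$ block. Suppose that each of $\imath_X(I)$, $\imath_{j-1}(I)$ and $\imath_j(I)$ differs from its conditional mean by less than $\delta(I)$, and that the event in (\ref{eq:split}) does not occur. Then, almost surely, $I$ is successful.
\end{Lemma}
\begin{proof}
Write $H=H(I)$ and $\delta=\delta(I)$. A heavy class of the leader fixes the answers to all queries. It would give $\imath_X(I)<H-2\delta$ for even $j$, and $\imath_j(I)<H-2\delta$ for odd $j$. The respective means are $H$ and $H-\delta$, so both cases are excluded. The leader's class is thus light and has exactly one partner.

Let $j$ be even, and suppose that the $Z$-class does not determine $Z^{(j-1)}$ on $I$. Then the class is light. Also, no query $(j,f)$ was used to form it, so it is a union of level sets of $Z^{(j-1)}$. Hence $\imath_{j-1}(I)\geq H-4\delta$. The mean of $\imath_{j-1}(I)$ is $H-\delta/\kappa\leq H-10\delta$, so this is excluded.

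Let $j$ be odd, and suppose that the $X$-class has $u>0$ open sites. Then the class is light, and Lemma \ref{lem:filler}(c) gives
\begin{equation*}
H+\delta>\imath_X(I)\geq H-4\delta+\frac{u}{2}\log\frac1{p_*}.
\end{equation*}
Since $\delta\leq\eta\kappa^j|I|$, we obtain $u\leq\gamma\kappa^j|I|$.
\end{proof}

Let $\mathcal{S}_j$ be the event that every site of $B(0,n_j)$ lies in a marker or in a successful level-$j$ block. Our margins are of the order of a standard deviation, so we do not claim that $\Pb[\mathcal{S}_j]$ tends to one. The following bound takes the place of such a statement.
\begin{Lemma}[Repeated Failure]
\label{lem:repeat}
For every finite set $J$ of levels,
\begin{equation*}
\Pb[\mathcal{S}_j\text{ fails for all }j\in J]\leq4\kappa^{8|J|}.
\end{equation*}
\end{Lemma}
\begin{proof}
See Appendix \ref{app:repeat}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}
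\subsection{Achievability}
\label{sec:ach}
We first show that the coupling of Lemma \ref{lem:limit} is the graph of an isomorphism. By Lemma \ref{lem:geom}(b), the level-$l$ holes satisfy, in every configuration,
\begin{equation}
\label{eq:holes}
\frac{|\{v\in B(0,n_l):v\text{ is a level-$l$ hole}\}|}{|B(0,n_l)|}\leq C\kappa^l.
\end{equation}
By translation invariance, the origin is a level-$l$ hole with probability at most $C\kappa^l$. Almost surely it is a hole at only finitely many levels. By Lemma \ref{lem:repeat}, almost surely $\mathcal{S}_j$ occurs for infinitely many even $j$ and for infinitely many odd $j$.

Lemma \ref{lem:geom}(c) gives two local decoding rules.
\begin{enumerate}
\item[(R1)] Let $j$ be even. The field $X$ on $B(v,8Ln_j)$ determines whether $v$ lies in a marker or in a successful level-$j$ block. If it does, the same data determine $Z^{(j-1)}_v$.
\item[(R2)] Let $j$ be odd. The field $Z^{(j)}$ on $B(v,8Ln_j)$ determines whether $v$ lies in a marker or in a successful level-$j$ block, and whether it is a level-$j$ hole. If it lies in one of the two and is not a hole, the same data determine $X_v$.
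\end{enumerate}
The letter $Z_0$ can be read from $Z^{(j-1)}_0$ for all large $j$. Hence each of the two fields is almost surely a finitary function of the other. We obtain an isomorphism $F_p$ from $X$ to $Z$. The same construction, with the same parameters, gives an isomorphism $F_q$ from $Y$ to $Z$. Define
\begin{equation*}
\phi:=F_q^{-1}\circ F_p,
\end{equation*}
and realize the three fields together by setting $Z=F_p(X)$ and $Y=\phi(X)$. We use the prefixes and superscripts $p$ and $q$ to distinguish the two constructions.

Fix a level $j$. Call an odd level $l<j$ \emph{usable} for the site $v$ if both of the following hold.
\begin{enumerate}
\item[(U1)] The site $v$ lies in a $q$-marker or in a successful level-$l$ $q$-block.
\item[(U2)] For some even level $a$ with $l<a\leq j$, every site of $B(v,n_a/2)$ lies in a $p$-marker or in a successful level-$a$ $p$-block.
\end{enumerate}
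Suppose that $l$ is usable for $v$ and that $v$ is not a level-$l$ $q$-hole. By (R1), the field $X$ on $B(v,9Ln_j)$ certifies (U2) and determines $Z^{(a-1)}$ on $B(v,n_a/2)$. We have $a-1\geq l$ and $n_a/2\geq50Ln_l$, so this includes $Z^{(l)}$ on $B(v,8Ln_l)$. By (R2) for the pair $(Y,Z)$, these data determine $Y_v$.

Let $l(v)$ be the largest usable level for $v$, with $l(v)=0$ if there is none. We have shown that
\begin{equation}
\label{eq:decomp}
\Pb[R_\phi>9Ln_j]\leq\Pb[l(0)=0]+\sum_{l<j,\ l\text{ odd}}\Pb[l(0)=l,\ 0\text{ is a level-$l$ $q$-hole}].
\end{equation}

For $0\leq l<j$, let $\Pi_l$ be the event that there is no pair of levels $l<l'<a\leq j$, with $l'$ odd and $a$ even, for which both $\mathcal{S}^q_{l'}$ and $\mathcal{S}^p_a$ occur. Such a pair would make $l'$ usable for every $v\in B(0,n_l)$, because $v\in B(0,n_{l'})$ and $B(v,n_a/2)\subset B(0,n_a)$. Therefore
\begin{equation}
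\label{eq:incl}
\{l(v)=l\}\subset\Pi_l\qquad\text{for all }v\in B(0,n_l).
\end{equation}
Let $m=\lfloor(l+j)/2\rfloor$. On $\Pi_l$, either $\mathcal{S}^q$ fails at all odd levels in $(l,m]$, or $\mathcal{S}^p$ fails at all even levels in $(m,j]$. Each of these two sets contains at least $(j-l)/4-1$ levels. Lemma \ref{lem:repeat} gives
\begin{equation}
\label{eq:Pi}
\Pb[\Pi_l]\leq C\kappa^{2(j-l)}.
\end{equation}

We now average over the position of the site. For odd $l<j$,
\begin{align}
\Pb[l(0)=l,\ 0\text{ is a level-$l$ $q$-hole}]
&=\frac{1}{|B(0,n_l)|}\sum_{v\in B(0,n_l)}\Pb[l(v)=l,\ v\text{ is a level-$l$ $q$-hole}]\label{eq:avg1}\\
&\leq C\kappa^l\,\Pb[\Pi_l]\label{eq:avg2}\\
&\leq C\kappa^j\kappa^{j-l},\label{eq:avg3}
\end{align}
where (\ref{eq:avg1}) is translation invariance, (\ref{eq:avg2}) follows from (\ref{eq:holes}) and (\ref{eq:incl}), and (\ref{eq:avg3}) follows from (\ref{eq:Pi}). The first term of (\ref{eq:decomp}) is at most $\Pb[\Pi_0]\leq C\kappa^{2j}$. Summing over $l$, we obtain
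\begin{equation*}
\Pb[R_\phi>9Ln_j]\leq C\kappa^j=C(n_0/n_j)^{d/2}.
\end{equation*}
The ratio $n_{j+1}/n_j$ is constant and the tail is monotone. Hence $\Pb[R_\phi>n]\leq Cn^{-d/2}$ for all $n$, with a constant that now depends on $n_0$. Exchanging $p$ and $q$ gives the same bound for $\phi^{-1}=F_p^{-1}\circ F_q$. This proves (\ref{eq:upper}).

\subsection{Converse}
We use the periodic model of Gabor \cite{gabor} and the comparison of information sums of Harvey and Peres \cite{hp}, keeping track of the dependence on $n$. No constant in this subsection depends on $\phi$.

Let $\tau=\Pb[R_\phi>n]$ and $N=kn$, where the integer $k\geq4$ will be fixed below. Let $\hat X$ be i.i.d.\ with law $p$ on $Q=[0,N)^d$, extended periodically. If the pattern of $\hat X$ on $B(v,n)$ determines the output of $\phi$ at $v$, let $\hat Y_v$ be that output. Otherwise let $\hat Y_v=*$. Then $\hat Y_v$ has the law of $Y_v$ erased on an event of probability $\tau$.

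Put $g(y)=-\log q(y)-h$ for $y\in\mathcal{Y}$, and $g(*)=0$. Define
\begin{equation*}
A=\sum_{v\in Q}\big(-\log p(\hat X_v)-h\big),\qquad A'=\sum_{v\in Q}g(\hat Y_v),\qquad K=|\{v\in Q:\hat Y_v=*\}|.
\end{equation*}

Fix a value of $\hat X$, and consider the cylinder formed by $m^d$ of its periods. The map $\phi$ sends almost all of this cylinder into the cylinder that prescribes the unerased symbols of $\hat Y$ in the $(m-2)^d$ inner periods. Since $\phi$ preserves measure, taking $m^d$-th roots and letting $m\to\infty$ gives
\begin{equation*}
\prod_{v\in Q}p(\hat X_v)\leq\prod_{v\in Q:\ \hat Y_v\neq*}q(\hat Y_v).
\end{equation*}
Equivalently, $A-A'+hK\geq0$. We also have $\E A=0$, $|\E A'|\leq CN^d\tau$ and $\E K=N^d\tau$. Thus
\begin{equation}
\label{eq:close}
\E|A-A'|\leq\E(A-A'+hK)+h\,\E K\leq CN^d\tau.
\end{equation}

Cut $Q$ into $2^d$ boxes whose sides have length $N-2n$ or $2n$. The $n$-neighborhood of each box $Q'$ has sides at most $N$, so $\hat X$ is i.i.d.\ on it. Consequently, $\sum_{v\in Q'}g(\hat Y_v)$ can be coupled with a sum of $|Q'|$ independent copies of $g(Y_0)$ at $L^1$ distance at most $C|Q'|\tau$.

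One box has volume $(1-2/k)^dN^d$, and we apply the central limit theorem to it. Each of the others has volume at most $2N^d/k$, and we bound its i.i.d.\ sum by its standard deviation. As $n\to\infty$,
\begin{equation}
\label{eq:cltY}
\Big|\E|A'|-\sigma(q)\sqrt{2/\pi}\,N^{d/2}\Big|\leq CN^d\tau+\big(Ck^{-1/2}+o(1)\big)N^{d/2}.
\end{equation}
Similarly, $\E|A|=(\sigma(p)\sqrt{2/\pi}+o(1))N^{d/2}$. Combining this with (\ref{eq:close}) and (\ref{eq:cltY}) yields
\begin{equation*}
CN^{d/2}\tau\geq\sqrt{2/\pi}\,|\sigma(p)-\sigma(q)|-Ck^{-1/2}-o(1).
\end{equation*}
Fixing $k$ large proves (\ref{eq:lower}) for all large $n$. The remaining values of $n$ follow by monotonicity, after decreasing $c$.

\section{Conclusion and Future Work}
\label{sec:concl}
We constructed, for any two finite-alphabet memoryless sources of equal entropy on $\Z^d$, a finitary isomorphism whose coding radius has tail $\mathcal{O}(n^{-d/2})$ in both directions. This order is exact when the varentropies differ. The code uses no arithmetic relation between the two distributions. It matches classes of approximately equal probability, and its analysis requires only that these classes be counted. The symbols left undecided in a block are comparable in number to the fluctuation of its information, and the converse shows that this many are necessary.

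We make no claim of optimality when the varentropies agree, and the examples of \cite{hp} show that lighter tails can then occur. We have also not optimized the constant in (\ref{eq:upper}) or considered the complexity of computing the matchings. It would be interesting to find the best constant, and to extend the result to Markov random fields and to other groups.

\appendices

\section{Proof of Lemma \ref{lem:filler}: Information in a Filler}
\label{app:filler}
Let $r$ be the letter distribution of $X$, of $Z$, or of some $Z^{(j)}$. In each case the marker word has probability $\alpha$. Define
\begin{equation*}
\Lambda(\lambda)=\sum_a r(a)^{1-\lambda},\qquad z_n(\lambda)=\sum_x r(x)^{1-\lambda},
\end{equation*}
where the second sum runs over the words of length $n$ that contain no marker. For $n<\ell$ we have $z_n=\Lambda^n$.

Append one letter to a marker-free word. The result is either marker-free, or a marker-free word followed by a marker. Every word of the second kind arises in this way, because markers do not overlap. Hence
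\begin{equation}
\label{eq:rec}
z_n(\lambda)=\Lambda(\lambda)z_{n-1}(\lambda)-\alpha^{1-\lambda}z_{n-\ell}(\lambda),\qquad n\geq\ell.
\end{equation}

The lines are independent. On each of them the markers form a stationary renewal process in which a gap has length $n$ with probability $\alpha z_n(0)$. By (\ref{eq:rec}), this law depends only on $\ell$ and $\alpha$. So $M$ has the same law for $X$ and for $Z$.

\emph{Part (a).} The conditional entropy of a filler of length $n$ is $z_n'(0)/z_n(0)+\log z_n(0)$. By (\ref{eq:rec}), it depends on $r$ only through $\alpha$ and the entropy $\Lambda'(0)$. It therefore equals $H(f)$ for both $X$ and $Z$.

Given $Z^{(0)}$, the indices of the deep letters are independent and geometric. Truncation at level $j$ removes entropy $\kappa^j\eta$ per deep letter, on average. This gives the formula for the mean, and the case $j=0$ gives $D(f)\leq H(f)$.

Replacing any letter by a deep letter cannot create a marker. Given the other letters of the filler, each letter is therefore deep with probability at least $\omega$. This gives the bounds on $D(f)$.

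\emph{Part (b).} The functions $\Lambda$ are analytic and bounded for complex $|\lambda|<1/2$, uniformly in $j$, and $\Lambda(0)=1$. By (\ref{eq:alpha}), there is $\lambda_0>0$, independent of $j$, such that
\begin{equation*}
|\Lambda(\lambda)-1|\leq\frac1{4\ell},\qquad|\alpha^{1-\lambda}|\leq\frac1{8\ell}\qquad\text{for complex }|\lambda|\leq2\lambda_0.
\end{equation*}
We claim that $|z_n/z_{n-1}-1|\leq1/(2\ell)$ on this disc. This is clear for $n<\ell$. If it holds for all smaller indices, then
\begin{equation*}
|z_{n-\ell}/z_{n-1}|\leq\big(1-\tfrac1{2\ell}\big)^{-(\ell-1)}\leq2,
\end{equation*}
and (\ref{eq:rec}) gives the claim for $n$.

Thus $\log z_n$ is analytic on the disc and has modulus at most $n$. Cauchy's estimate bounds its second derivative by $Cn$ for $|\lambda|\leq\lambda_0$. Up to an affine function of $\lambda$, $\log z_n(\lambda)$ is the log moment generating function of $\xi$. This proves (b).

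\emph{Part (c).} At $\lambda=0$ we have $1\leq z_{n-\ell}/z_{n-1}\leq2$, so (\ref{eq:rec}) gives
\begin{equation}
\label{eq:zn}
(1-2\alpha)^n\leq z_n(0)\leq(1-\alpha)^{n-\ell}.
\end{equation}
By (\ref{eq:alpha}), each $X$-content of length $n$ has probability at most $p_*^n/z_n(0)\leq p_*^{n/2}$.

\section{Proof of Lemma \ref{lem:geom}: Geometry of the Blocks}
\label{app:geom}
\emph{Part (a).} Since $k_j=\mathcal{O}(\log n_j)$, we have $(k_j+1)\ell\leq n_j$. This gives the range of dependence.

A site is a candidate with probability $(1-\alpha)\alpha^{k_j}$. Two distinct candidates start disjoint runs, so two given sites are both candidates with probability at most $\alpha^{2k_j}$. A site is therefore a center with probability at least
\begin{equation*}
(1-\alpha)\alpha^{k_j}-(2n_j+1)^d\alpha^{2k_j}\geq\frac{\alpha^{k_j}}{2}\geq\frac{\alpha}{8\cdot3^dn_j^d},
\end{equation*}
where the last step uses the minimality of $k_j$. A cube of side $n_j$ has $n_j^d$ sites and contains at most one center. It thus contains one with probability at least $c_1$.

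\emph{Part (b).} The bound on the filler lengths follows by induction. Also by induction, all sites of a stage-$j$ unit lie within distance
\begin{equation}
\label{eq:unit}
\max\{2Ln_{j-1},w_j\}\leq n_j/50
\end{equation}
of its anchor. Hence a level-$j$ block lies within distance $Ln_j+n_j/50\leq2Ln_j$ of its center, which also bounds its size. A block that meets $B(0,n_j)$ has its center in $B(0,(2L+1)n_j)$. This ball is covered by $(4L+3)^d$ cubes of side $n_j$, each of which contains at most one center.

\emph{Part (c).} A level-$j$ block that contains $v$ has its center in $B(v,2Ln_j)$, and the anchors of its units lie in $B(v,3Ln_j)$. The attachment of any unit anchored in that ball depends only on the centers in $B(v,4Ln_j)$. These centers are determined within $B(v,(4L+2)n_j)$.

By (\ref{eq:unit}), the sites of such units lie in $B(v,(3L+1)n_j)$. The stage-$j$ unit that contains a given site, if there is one, is either the highest earlier block containing that site or a filler of length at most $w_j$. By induction it is determined within distance $n_j$ of the site. All these data lie in $B(v,8Ln_j)$. They involve only markers, which are visible in both $X$ and $Z^{(0)}$.

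\emph{Part (d).} Let $\mathcal{N}_j$ be the event that at least one of the following occurs:
\begin{enumerate}
\item some filler that meets $B(0,4Ln_j)$ is longer than $w_j$;
\item for some $u\in B(0,3Ln_j)$, markers cover more than half of $B(u,n_j/4)$.
\end{enumerate}
By (\ref{eq:zn}), a given site lies in a filler longer than $w_j$ with probability at most $Ce^{-cw_j}$. A site lies in a marker with probability $\ell\alpha\leq1/16$. These indicators are independent within each residue class of the first coordinate modulo $2\ell$. Hoeffding's inequality, applied to each class, bounds the second event by $Ce^{-cn_j^d}$ for each $u$. A union bound gives $\Pb[\mathcal{N}_j]\leq e^{-cw_j}$ for large $n_0$.

Suppose that $\mathcal{N}_j$ does not occur and that a center lies in $B(0,(L-2)n_j)$. Each site of $B(0,n_j)$ outside the markers belongs to a stage-$j$ unit. By (\ref{eq:unit}), its anchor lies in $B(0,2n_j)$, so the unit is attached to some center $u\in B(0,3Ln_j)$.

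Every site of $B(u,n_j/4)$ outside the markers belongs to a unit whose anchor is at distance less than $n_j/2$ from $u$. All other centers are farther than $n_j$ from $u$, so this unit is attached to $u$. The block of $u$ therefore has at least $\frac12(n_j/2)^d\geq(n_j/4)^d$ sites, and it is large.

\section{Proof of Lemma \ref{lem:repeat}: Repeated Failure}
\label{app:repeat}
By Lemmas \ref{lem:geom}(d) and \ref{lem:success}, a failure of $\mathcal{S}_j$ almost surely has one of four causes.
\begin{enumerate}
\item[(F1)] The ball $B(0,(L-2)n_j)$ contains no level-$j$ center.
\item[(F2)] The event $\mathcal{N}_j$ occurs, or the event in (\ref{eq:split}) occurs in a large level-$j$ block that meets $B(0,n_j)$.
\item[(F3)] In some large level-$j$ block $I$ that meets $B(0,n_j)$, the quantity $\imath_X(I)$ differs from its conditional mean by at least $\delta(I)$.
\item[(F4)] The same happens for $\imath_{j-1}(I)$ or for $\imath_j(I)$.
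\end{enumerate}
We show that, for each cause and each set $J'$ of $m\geq1$ levels,
\begin{equation}
\label{eq:cause}
\Pb[\text{the cause occurs at every level of }J']\leq\epsilon^m.
\end{equation}
If all levels of $J$ fail, then one cause occurs on a subset of at least $|J|/4$ levels. A union bound over causes and subsets then gives $4\cdot2^{|J|}\epsilon^{|J|/4}=4\kappa^{8|J|}$, as required.

\emph{Cause (F1).} For each level $j$, consider the cubes $(x,0,\dots,0)+[0,n_j)^d$, where $x$ runs from $Ln_j/4$ up to $Ln_j/2$ in steps of $6n_j$. There are at least $L/24$ of them, and they lie in $B(0,(L-2)n_j)$. Their $2n_j$-neighborhoods are pairwise disjoint, both within one level and across levels. By Lemma \ref{lem:geom}(a), the events that these cubes contain centers of their respective levels are independent, and each has probability at least $c_1$. The bound (\ref{eq:cause}) follows from (\ref{eq:L}).

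\emph{Cause (F2).} By Lemma \ref{lem:geom} and (\ref{eq:split}), this cause has probability at most
\begin{equation*}
e^{-cw_j}+(5L)^de^{-\sqrt{n_j}}\leq\epsilon^j
\end{equation*}
at level $j$, for all $j$, once $n_0$ is large. The largest level in $J'$ is at least $m$, which gives (\ref{eq:cause}).

\emph{Causes (F3) and (F4).} Each of these causes involves only one of the two fields. Given $M$, the fillers of that field are independent. Condition on $M$. For each $j\in J'$, choose a large block $I_j$ that meets $B(0,n_j)$, a sign, and for (F4) one of the two truncations. There are at most $(4(5L)^d)^m$ such choices.

For a fixed choice, let $\Delta_j$ be the signed and centered information of $I_j$, and put
\begin{equation*}
\Delta=\sum_{j\in J'}n_j^{-d/2}\Delta_j.
\end{equation*}
If $\Delta_j\geq\delta(I_j)$ for all $j\in J'$, then (\ref{eq:delta}) gives $\Delta\geq cmn_0^{d/2}$.

Write $\Delta=\sum_f\Delta_f$, where $\Delta_f$ collects the terms that belong to the filler $f$. The variables $\Delta_f$ are conditionally independent. Let $j(f)$ be the lowest level $j\in J'$ with $f\in I_j$, and put
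\begin{equation*}
a_f=\sum_{j\in J':\,f\in I_j}n_j^{-d/2}\leq2n_{j(f)}^{-d/2}\leq\lambda_0.
\end{equation*}
Then $\Delta_f$ is a convex combination of variables $\pm a_f\xi$, with $\xi$ as in Lemma \ref{lem:filler}(b). By convexity of the exponential, $\E[e^{\Delta_f}\mid M]\leq e^{C|f|a_f^2}$. By Lemma \ref{lem:geom}(b),
\begin{equation*}
\sum_f|f|a_f^2\leq4\sum_{j\in J'}|I_j|\,n_j^{-d}\leq4(5L)^dm.
\end{equation*}
Markov's inequality now bounds the probability for the fixed choice by $\exp\big(m(C-cn_0^{d/2})\big)$. For large $n_0$, the sum over all choices is at most $\epsilon^m$. This proves (\ref{eq:cause}) and completes the proof.

\end{document}
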